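\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\mathbb{S}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\me}[1]{\mathrm{e}^{#1}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Minimality of $x/|x|$]{Minimality of the map $x/|x|$ for the fractional Dirichlet energy of every order in every dimension}
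\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The map $x/|x|$ is the model singularity of harmonic maps into spheres. We prove that it is the unique minimizer of the Dirichlet energy of $(-\Delta)^{\alpha/2}$ among maps into $\bs^{n-1}$ with the same exterior values, for all $n\geq2$ and $\alpha\in(0,2)$ (Theorem~\ref{main}). The result extends to the cylindrical maps $x'/|x'|$ and to complete Bernstein functions of the Laplacian. The proof combines subordination to resolvents with a ground state transformation in the angular momentum channel $\ell=1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

\subsection{Fractional harmonic maps and classical results on $x/|x|$}

Fix $d\geq2$ and $\alpha\in(0,2)$. The Dirichlet form of $(-\Delta)^{\alpha/2}$ on vector-valued functions is
\begin{align}\label{eq:form}
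\ce[\psi]:=\frac12\iint_{\R^d\times\R^d}|\psi(x)-\psi(y)|^2\,\nu(x-y)\,dx\,dy,
\end{align}
where
\begin{align}\label{eq:nu}
\nu(z):=\frac{2^\alpha\Gamma((d+\alpha)/2)}{\pi^{d/2}|\Gamma(-\alpha/2)|}\,|z|^{-d-\alpha}.
\end{align}
For maps into a sphere one localizes this form. If $\Omega\subset\R^d$ is bounded and open, then
\begin{align}\label{eq:formlocal}
\ce_\Omega[u]:=\frac12\iint_{(\R^d\times\R^d)\setminus(\Omega^c\times\Omega^c)}|u(x)-u(y)|^2\,\nu(x-y)\,dx\,dy.
\end{align}
A map into $\bs^{n-1}$ is a \emph{minimizing $\alpha/2$-harmonic map} in $\Omega$ if its energy $\ce_\Omega$ is finite and cannot be lowered by changing the map inside $\Omega$, with values still in $\bs^{n-1}$. The study of fractional harmonic maps was initiated by Da Lio and Rivi\`ere \cite{DLR}. For the partial regularity theory see \cite{MS,MP,MPS}, and for recent developments see \cite{CFP,HXZ}.

Throughout, $2\leq n\leq d$, $x=(x',x'')\in\R^n\times\R^{d-n}$, and
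\[
H(x):=\frac{x'}{|x'|}\in\bs^{n-1}.
\]
For the classical energy $\int|\nabla u|^2$, which is finite on $H$ only for $n\geq3$, the minimality of $H$ is a basic fact of the theory. When $d=n$, it was proved by J\"ager and Kaul \cite{JK} for $n\geq7$, by Brezis, Coron, and Lieb \cite{BCL} for $n=3$, and by Lin \cite{Lin} for all $n\geq3$. Coron and Gulliver \cite{CG} also treated $d>n$.

In the fractional setting, Millot and Pegon \cite{MP} proved that $H$ is minimizing when $d=n=2$ and $\alpha=1$. In high dimensions, minimality follows from Hardy's inequality, as we recall next. To our knowledge, the question has remained open in the other cases. These include $n=2$ with $\alpha\neq1$, and $n=3$ with $\alpha=1$.

\subsection{Angular momentum and the Hardy threshold}\label{ss:hardy}

Let $d=n$ in this subsection. The components of $H$ are spherical harmonics of degree one, so they belong to the angular momentum channel $\ell=1$. Bogdan and Merz \cite{BM} showed that the fractional Laplacian in channel $\ell$ can be treated through subordinated Bessel heat kernels of dimension $n+2\ell$. These kernels are positive. A sign-changing function $|x|^{-\sigma}Y_{\ell,m}(x/|x|)$ therefore acts as a ground state, and one may divide by its radial part. The case $\ell=1$, $\sigma=0$ is the map $H$, and the corresponding coupling constant is
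\begin{align}\label{eq:Phi}
\Phi:=\frac{2^\alpha\,\Gamma\left(\frac{1+\alpha}2\right)\Gamma\left(\frac{n+1}2\right)}{\Gamma\left(\frac12\right)\Gamma\left(\frac{n+1-\alpha}2\right)}.
\end{align}
The ground state equation $(-\Delta)^{\alpha/2}H=\Phi|x|^{-\alpha}H$ says that $H$ is a critical point of $\ce_\Omega$. If $|H+\psi|=1$ and $\psi=0$ outside $\Omega$, then $2H\cdot\psi=-|\psi|^2$, and so
\begin{align}\label{eq:difference}
\ce_\Omega[H+\psi]-\ce_\Omega[H]=\ce[\psi]-\Phi\int_{\R^n}\frac{|\psi(x)|^2}{|x|^\alpha}\,dx .
\end{align}
The right-hand side is nonnegative if $\psi$ has no radial component \cite{Yafaev,BM}. A competitor need not have this property. For general $\psi$, the linear theory only offers the constant of the channel $\ell=0$ \cite{Herbst},
\[
\kappa_{\rm c}:=2^\alpha\,\frac{\Gamma((n+\alpha)/4)^2}{\Gamma((n-\alpha)/4)^2}.
\]
Thus Hardy's inequality proves minimality when $\Phi\leq\kappa_{\rm c}$. As $\alpha\to2$, this condition becomes $n-1\leq(n-2)^2/4$, which is the range of J\"ager and Kaul. For $\alpha=1$ it fails when $2\leq n\leq5$. For instance, if $n=3$, then $\Phi=4/\pi$ and $\kappa_{\rm c}=2/\pi$.

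\subsection{Main result}

We settle the question in all cases.

\begin{theorem}\label{main}
Let $2\leq n\leq d$, $\alpha\in(0,2)$, and let $\Omega\subset\R^d$ be bounded and open. Then $\ce_\Omega[H]<\infty$. If $u:\R^d\to\bs^{n-1}$ is measurable and $u=H$ a.e.\ outside $\Omega$, then
\[
\ce_\Omega[u]\geq\ce_\Omega[H],
\]
and equality holds only if $u=H$ a.e.
\end{theorem}

Theorem~\ref{main} comes from a representation that holds for a larger class of kernels. For $\lambda>0$, let $G_\lambda:=\lambda(\lambda-\Delta)^{-1}$, and let $g_\lambda$ be its convolution kernel on $\R^d$. Let $\mu\neq0$ be a positive Borel measure on $(0,\infty)$ with $\int(1+\lambda)^{-1}\mu(d\lambda)<\infty$. We write $\ce^\mu$ and $\ce^\mu_\Omega$ for \eqref{eq:form} and \eqref{eq:formlocal} with $\nu$ replaced by
\[
\nu_\mu:=\int g_\lambda\,\mu(d\lambda).
\]
Then $\ce^\mu$ is the form of $\Psi(-\Delta)$, where $\Psi(z)=\int z(\lambda+z)^{-1}\mu(d\lambda)$. These $\Psi$ are the complete Bernstein functions without killing and drift \cite[Chapter~6]{SSV}. We also define
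\begin{align}\label{eq:f}
f(r):=r\int_0^1(1-\theta^2)^{\frac{n-1}2}\me{-r\theta}\,d\theta,
\qquad
\cv_\mu(x):=\int\big(1-f(\sqrt\lambda|x'|)\big)\,\mu(d\lambda),
\end{align}
and, for $\psi\in L^2(\R^d;\R^n)$,
\begin{align}\label{eq:I}
\ci_\lambda[\psi]:=\int_{\R^d}f(\sqrt\lambda|x'|)\,|\psi(x)|^2\,dx-\langle\psi,G_\lambda\psi\rangle .
\end{align}

\begin{theorem}\label{representation}
Let $2\leq n\leq d$, and let $\psi\in L^2(\R^d;\R^n)$ satisfy $|H+\psi|=1$ a.e. If $\psi\neq0$, then $\ci_\lambda[\psi]>0$ for every $\lambda>0$. Moreover,
\begin{align}\label{eq:gsr}
\ce^\mu[\psi]=\int_{\R^d}\cv_\mu|\psi|^2\,dx+\int\ci_\lambda[\psi]\,\mu(d\lambda).
\end{align}
If $\psi=0$ a.e.\ outside a bounded open set $\Omega$, then also
\begin{align}\label{eq:energyrep}
\ce^\mu_\Omega[H+\psi]=\ce^\mu_\Omega[H]+\int\ci_\lambda[\psi]\,\mu(d\lambda).
\end{align}
Both identities hold in $[0,\infty]$.
\end{theorem}

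\begin{remarks}
(1) Theorem~\ref{representation} covers, for example, $\sqrt{m^2-\Delta}-m$ and $\log(1-\Delta)$. For each such operator, $H$ is the unique minimizer in $\Omega$ whenever its energy is finite.\\
(2) The dimension of the target matters. Formula \eqref{eq:difference} remains true for maps into $\bs^n\supset\bs^{n-1}$. If $\Phi>\kappa_{\rm c}$, choose $\eta\in C_c^\infty(\R^n\setminus\{0\})$ violating Hardy's inequality with constant $\Phi$. For small $\epsilon$, the map $(\sqrt{1-\epsilon^2\eta^2}\,H,\epsilon\eta)$ then has less energy than $H$.\\
(3) We do not classify all $0$-homogeneous minimizers. For $d=n=2$ and $\alpha=1$, this was done in \cite{MP}.
\end{remarks}

For the fractional Laplacian, \eqref{eq:gsr} says that the constraint restores the Hardy constant $\Phi$, even when $\Phi>\kappa_{\rm c}$.

\begin{corollary}\label{hardycor}
Let $2\leq n\leq d$ and $\alpha\in(0,2)$. If $\psi\in H^{\alpha/2}(\R^d;\R^n)\setminus\{0\}$ and $|H+\psi|=1$ a.e., then
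\[
\ce[\psi]>\Phi\int_{\R^d}\frac{|\psi(x)|^2}{|x'|^\alpha}\,dx .
\]
\end{corollary}

\subsection{Implications and comparison with related results}

By Theorem~\ref{main}, $H$ is an explicit minimizer whose singular set is a plane of codimension $n$. The choice $n=2$ shows that the bound $d-2$ for the dimension of the singular set of minimizers \cite{MS,MPS} is attained for every order. This includes $\alpha<1$, where maps of finite energy may even have jumps.

The proof in \cite{MP} uses the harmonic extension and its relation to conformal maps of the disc, which is particular to $n=2$ and $\alpha=1$. Lin's proof rests on a pointwise inequality for the gradient and a null Lagrangian. We use his theorem, but only to control the behavior at infinity of an auxiliary local problem.

Maps into $\bs^0$ correspond to nonlocal minimal surfaces. There the minimality of the Simons cone was recently established by Novaga and Paolini \cite{NP} for orders close to one, and by del Pino and Wei \cite{dPW} for all orders. Our argument is independent of these works.

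\subsection{Idea of the proof of Theorem~\ref{main}}

We follow the principle of \cite{BM}: reduce to a second-order operator by subordination, and then divide by the positive radial part of the oscillating ground state. Here we subordinate to resolvents, because each of them gives a \emph{local} variational problem. Indeed, the form of $1-G_1$ at $u$ is formally the minimum over $v$ of $\int|\nabla v|^2+|v-u|^2$. Minimizing also over unit vectors $u(x)$ leaves
\begin{align}\label{eq:GL}
\int\big(|\nabla v|^2+(1-|v|)^2\big)\,dx .
\end{align}
This is a Ginzburg--Landau energy with a potential that is not differentiable at $0$. Its equivariant vortex is $G_1H=fH$. The minimality of $H$ for all kernels $\nu_\mu$ thus reduces to the minimality of one explicit vortex.

For smooth potentials, the entire vortex was characterized by Mironescu \cite{Mironescu} for $n=2$, by Millot and Pisante \cite{MiPi} for $n=3$, and by Pisante \cite{Pisante} in higher dimensions. Two ideas in Section~\ref{s:local} come from these papers. One is to apply a Pohozaev argument to the quotient of a solution by the radial profile. The other is to obtain the vortex as a limit of minimizers in large balls. Since the potential in \eqref{eq:GL} is not smooth, we give complete proofs. The new step is the passage from \eqref{eq:GL} to the nonlocal constrained problem.

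\subsection{Organization and notation}

Section~\ref{s:kernels} treats the kernels and the profile $f$. Section~\ref{s:local} proves rigidity and minimality of the vortex. Section~\ref{s:connection} relates \eqref{eq:GL} to $\ci_\lambda$, and Section~\ref{s:proof} concludes the proofs. The appendices contain the uniqueness statement in Lin's theorem and two computations.

We write $B_r(a)$ for open balls, $B_r:=B_r(0)$, and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R^d;\R^n)$. The gradient and the Laplacian on $\bs^{n-1}$ are $\nabla_\bs$ and $\Delta_\bs$, and
\[
\Lambda:=(n-1)\,|\bs^{n-1}| .
\]
Constants $C$ depend only on $n$.

\section{Subordinated resolvent kernels}\label{s:kernels}

\subsection{Properties of the kernels}

Let $P_t(z)=(4\pi t)^{-d/2}\me{-|z|^2/(4t)}$. Then
\[
g_\lambda(z)=\lambda\int_0^\infty\me{-\lambda t}P_t(z)\,dt=\lambda^{d/2}g_1(\sqrt\lambda\,z)
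\]
is an even probability density. Hence, for $\psi\in L^2$,
\begin{align}\label{eq:resolventform}
\frac12\iint|\psi(x)-\psi(y)|^2g_\lambda(x-y)\,dx\,dy=\langle\psi,(1-G_\lambda)\psi\rangle .
\end{align}

\subsection{The resolvent in the channel $\ell=1$}

\begin{proposition}\label{profile}
We have $G_\lambda H=f(\sqrt\lambda|x'|)H$. The function $f$ is smooth on $[0,\infty)$, and $f(0)=0<f'(0)$. For $r>0$,
\begin{align}
&1-f(r)=(n-1)\int_0^1\theta\,(1-\theta^2)^{\frac{n-3}2}\me{-r\theta}\,d\theta,\label{eq:oneminusf}\\
&f''+\frac{n-1}rf'-\frac{n-1}{r^2}f=f-1,\label{eq:ode}\\
&0<f<1,\qquad 0<\gamma(r):=\frac{rf'(r)}{f(r)}<1.\label{eq:gamma}
\end{align}
Finally, $\gamma(0+)=1$ and
\begin{align}\label{eq:asymptotics}
r^2(1-f(r))\to n-1,\qquad r^3f'(r)\to2(n-1)\qquad\text{as }r\to\infty .
\end{align}
\end{proposition}

\begin{proof}
Since $H$ is $0$-homogeneous and independent of $x''$, we may take $\lambda=1$ and $d=n$. In the channel $\ell=1$, the heat semigroup acts on radial factors as the Bessel semigroup of dimension $n+2$. For Gaussians this reads
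\[
P_t*\big(x\,\me{-s|x|^2}\big)=x\,(1+4st)^{-\frac{n+2}2}\exp\Big(-\frac{s|x|^2}{1+4st}\Big),\qquad s>0,
\]
as one checks by differentiating the formula for $P_t*\me{-s|x|^2}$. We integrate against $(\pi s)^{-1/2}ds$ and substitute $\theta^2=4st/(1+4st)$. This gives
\[
P_t*H(x)=\frac{x}{\sqrt{\pi t}}\int_0^1(1-\theta^2)^{\frac{n-1}2}\me{-\theta^2|x|^2/(4t)}\,d\theta .
\]
Since $\int_0^\infty(\pi t)^{-1/2}\me{-t-b^2/(4t)}dt=\me{-b}$ for $b\geq0$, we get $G_1H=f(|x|)H$.

Equation \eqref{eq:ode} is $(1-\Delta)(fH)=H$ in polar coordinates. An integration by parts in \eqref{eq:f} yields \eqref{eq:oneminusf}, whence $f<1$ and $f'>0$. By \eqref{eq:f}, $f(r)/r$ is smooth and positive on $[0,\infty)$ and has negative derivative. This gives $\gamma<1$ and $\gamma(0+)=1$. For \eqref{eq:asymptotics}, use \eqref{eq:oneminusf} and its derivative. The range $\theta>1/2$ contributes an exponentially small amount, and on the rest we rescale $\theta\mapsto\theta/r$ and apply dominated convergence.
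\end{proof}

\subsection{The fractional Laplacian}

\begin{proposition}\label{fractional}
Let $\alpha\in(0,2)$ and $\mu(d\lambda)=\pi^{-1}\sin(\pi\alpha/2)\,\lambda^{\alpha/2-1}d\lambda$. Then $\nu_\mu=\nu$ and $\cv_\mu(x)=\Phi|x'|^{-\alpha}$.
\end{proposition}

The computation is in Appendix~\ref{a:computations}.

\section{Ground state transformation for the local problem}\label{s:local}

In this section $d=n$. We put
\[
W(v):=(1-|v|)^2,\qquad e(v):=|\nabla v|^2+W(v),\qquad E(v;D):=\int_De(v)\,dx,
\]
and we call $U:=G_1H=f(|x|)H$ the vortex. By Proposition~\ref{profile}, $e(U)$ is bounded and
\begin{align}\label{eq:eU}
e(U)=f'^2+\frac{n-1}{r^2}f^2+(1-f)^2=\frac{n-1}{r^2}+O(r^{-4}),\qquad r=|x|\to\infty .
\end{align}

\begin{definition}
Let $D\subset\R^n$ be open. A map $v\in W^{2,2}_\loc(D;\R^n)$ is a \emph{solution} in $D$ if $|v|\leq1$ and
\begin{align}\label{eq:EL}
-\Delta v+v=q,\qquad |q|\leq1,\qquad q\cdot v=|v|\qquad\text{a.e.\ in }D,
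\end{align}
for some measurable $q$.
\end{definition}

For example, $U$ is a solution in $\R^n$ with $q=H$. Every solution satisfies $|\Delta v|\leq2$. By the interior $L^p$ estimates \cite[Chapter~9]{GT}, $v\in W^{2,p}_\loc$ for all $p<\infty$, and $\|v\|_{C^{1,1/2}(B_{1/2}(a))}\leq C$ whenever $B_1(a)\subset D$. The conditions on $q$ survive if $v$ converges locally uniformly and $q$ converges weak-$*$. Hence a sequence of solutions in domains exhausting $\R^n$ has a subsequence converging in $C^1_\loc$ to a solution in $\R^n$.

For a solution $v$ and $B_r(a)\Subset D$, we define
\begin{align*}
M_a(r)&:=r^{2-n}E(v;B_r(a)),\\
\Pi_a(r)&:=r^{3-n}\int_{\partial B_r(a)}\big(e(v)-2|\partial_rv|^2\big)\,dS,
\end{align*}
where $\partial_r$ is the radial derivative with respect to $a$. The two results of this section are the following.

\begin{proposition}\label{rigidity}
Let $v$ be a solution in $\R^n$ such that $v(a)=0$ and
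\begin{align}\label{eq:hypothesis}
\liminf_{r\to\infty}\Pi_a(r)\leq\Lambda .
\end{align}
Then $v=OU(\cdot-a)$ for some orthogonal matrix $O$.
\end{proposition}

\begin{theorem}\label{vortex}
Let $n\geq2$, let $B$ be a ball, and let $\phi\in C_c^\infty(B;\R^n)$. Then $E(U+\phi;B)\geq E(U;B)$.
\end{theorem}

We first record the Pohozaev identity and the monotonicity formula.

\begin{lemma}\label{pohozaev}
If $v$ is a solution in $D$ and $B_r(a)\Subset D$, then
\begin{align}\label{eq:pohozaev}
\Pi_a(r)=r^{2-n}\int_{B_r(a)}\big((n-2)|\nabla v|^2+nW(v)\big)\,dx .
\end{align}
Moreover, $M_a'(r)\geq0$ and $\Pi_a(r)\leq(n-2)M_a(r)+rM_a'(r)$.
\end{lemma}

\begin{proof}
Let $a=0$. On $\{v\neq0\}$ we have $q=v/|v|$. On $\{v=0\}$, both $\nabla v$ and $\nabla|v|$ vanish a.e. Therefore,
\begin{align}\label{eq:chain}
\partial_jW(v)=2(v-q)\cdot\partial_jv=2\Delta v\cdot\partial_jv\qquad\text{a.e.}
\end{align}
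The vector field $X$ with components $X_j=e(v)x_j-2(x\cdot\nabla v)\cdot\partial_jv$ is continuous and belongs to $W^{1,2}_\loc$. By \eqref{eq:chain}, $\Div X=(n-2)|\nabla v|^2+nW(v)$. The divergence theorem gives \eqref{eq:pohozaev}. Next,
\[
(n-2)M_0+rM_0'=r^{3-n}\int_{\partial B_r}e(v)\,dS\geq\Pi_0\geq(n-2)M_0,
\]
where the last step uses \eqref{eq:pohozaev}. This proves the remaining claims.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
Let $a=0$. Write $x=r\omega$ with $\omega\in\bs^{n-1}$, and denote $r\partial_r$ by a dot. We divide by the radial profile and set
\[
w:=\frac{v}{f(r)},\qquad c(r):=\frac{r^2}{f(r)} .
\]
By \eqref{eq:EL} and \eqref{eq:ode},
\[
f\Delta w+2f'\partial_rw+\frac{n-1}{r^2}fw=w-q .
\]
After multiplication by $c$, this becomes
\begin{align}\label{eq:w}
\ddot w+(n-2+2\gamma)\dot w+\Delta_\bs w+(n-1)w=c\,(w-q).
\end{align}
Consider
\[
K(r):=\int_{\bs^{n-1}}\Big(|\dot w|^2-|\nabla_\bs w|^2+(n-1)|w|^2-c\,(1-|w|)^2\Big)\,d\omega .
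\]
Away from the origin, $w$ is $C^1$ and locally in $W^{2,2}$. So $K$ is locally absolutely continuous, and it may be differentiated as for smooth $w$. Since $q\cdot w=|w|$, we have $r\partial_r(1-|w|)^2=2(w-q)\cdot\dot w$ a.e., as in \eqref{eq:chain}. Using \eqref{eq:w} and $\dot c=(2-\gamma)c$, we obtain
\begin{align}\label{eq:Kdot}
\dot K=-\int_{\bs^{n-1}}\Big(2(n-2+2\gamma)|\dot w|^2+(2-\gamma)\,c\,(1-|w|)^2\Big)\,d\omega .
\end{align}
By \eqref{eq:gamma}, both coefficients are strictly positive. In particular, $K$ is nonincreasing.

\smallskip
\emph{The limit $r\to0$.} Let $A:=Dv(0)/f'(0)$. Since $v\in C^1$ and $v(0)=0$, we have, uniformly in $\omega$,
\[
w\to A\omega,\qquad\nabla_\bs w\to\nabla_\bs(A\omega),\qquad\dot w=\frac{\dot v-\gamma v}{f}\to0 .
\]
Also $c\to0$. The components of $A\omega$ lie in the channel $\ell=1$, where $-\Delta_\bs=n-1$. Hence $K(0+)=0$.

\smallskip
\emph{The limit $r\to\infty$.} In terms of $v$,
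\begin{align*}
f^2K&=\int_{\bs^{n-1}}\Big(|\dot v-\gamma v|^2-|\nabla_\bs v|^2+(n-1)|v|^2-\frac{r^2}f(f-|v|)^2\Big)\,d\omega,\\
\Pi_0&=\int_{\bs^{n-1}}\Big(-|\dot v|^2+|\nabla_\bs v|^2+r^2(1-|v|)^2\Big)\,d\omega .
\end{align*}
We add these and use $(1-\rho)^2-(f-\rho)^2/f=(1-f)(1-\rho^2/f)$. Then
\[
f^2K+\Pi_0=\int_{\bs^{n-1}}\Big(\gamma^2|v|^2-2r\gamma\,v\cdot\partial_rv+(n-1)|v|^2+r^2(1-f)\big(1-|v|^2/f\big)\Big)\,d\omega .
\]
Here $v$ and $\nabla v$ are bounded. By \eqref{eq:asymptotics}, $r\gamma\to0$, $f\to1$, and $r^2(1-f)\to n-1$. The integrand therefore tends to $n-1$ uniformly, and $f^2K+\Pi_0\to\Lambda$. Now \eqref{eq:hypothesis} gives $\limsup_{r\to\infty}f^2K\geq0$.

\smallskip
Since $K$ is nonincreasing and $K(0+)=0$, it follows that $K\equiv0$. By \eqref{eq:Kdot}, $\dot w=0$ and $|w|=1$. Thus $w(r\omega)=A\omega$ for all $r>0$, and $|A\omega|=1$ for all $\omega$. So $A$ is orthogonal and $v=AU$.
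\end{proof}

\begin{proof}[Proof of Theorem~\ref{vortex}]
\emph{Step 1. Minimizers in balls.} For $R\geq1$, let $v_R$ minimize $E(\cdot;B_R)$ in $U+H^1_0(B_R;\R^n)$. Such a map exists by the direct method. Outside $B_R$ we put $v_R:=U$.

Choose a measurable unit field $q_R$ with $q_R\cdot v_R=|v_R|$. For every $v$ we have $|v-q_R|^2\geq W(v)$, with equality for $v=v_R$. Hence $v_R$ also minimizes $\int_{B_R}|\nabla v|^2+|v-q_R|^2$ in the same class, and
\[
-\Delta v_R+v_R=q_R\quad\text{in }B_R .
\]
The maximum principle, applied to $\xi\cdot v_R$ for unit vectors $\xi$, gives $|v_R|\leq1$. So $v_R$ is a solution in $B_R$.

The difference $\phi_R:=v_R-U$ vanishes on $\partial B_R$ and satisfies $|(1-\Delta)\phi_R|\leq2$ in $B_R$. Therefore $v_R\in W^{2,p}(B_R)$ for all $p<\infty$, and \eqref{eq:pohozaev} holds also for $a=0$ and $r=R$, with derivatives taken from inside. Comparing $\xi\cdot\phi_R$ with the barriers $2(1-\me{\eta\cdot x-R})$, $|\eta|=1$, we get $|\phi_R(x)|\leq2(R-|x|)$. The interior gradient estimate on balls of radius $\min\{1,R-|x|\}$ now shows that $v_R$ is Lipschitz on $\R^n$, with a constant $L$ depending only on $n$.

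We claim that there are $R_k\to\infty$, points $a_k\in B_{R_k}$, and an orthogonal matrix $O$ such that
\begin{align}\label{eq:claim}
R_k-|a_k|\to\infty\qquad\text{and}\qquad v_{R_k}(\cdot+a_k)\to OU\quad\text{in }C^1_\loc(\R^n).
\end{align}
This suffices. Indeed, for large $k$ the map $v_{R_k}(\cdot+a_k)$ minimizes the energy in $B$. We compare it with $v_{R_k}(\cdot+a_k)+O\phi$ and let $k\to\infty$. Since $E$ is invariant under $v\mapsto Ov$, the theorem follows.

\smallskip
\emph{Step 2. Proof of \eqref{eq:claim} for $n=2$.} On $\partial B_R$ we have $v_R=f(R)H$. So \eqref{eq:pohozaev} reads
\begin{align}\label{eq:planar}
2\int_{B_R}W(v_R)\,dx+R\int_{\partial B_R}|\partial_rv_R|^2\,dS=2\pi\big(f(R)^2+R^2(1-f(R))^2\big).
\end{align}
The right-hand side tends to $2\pi$ as $R\to\infty$. In the sense of distributions on $\R^2$,
\[
-\Delta v_R+v_R=q_R+N_R\,dS|_{\partial B_R},\qquad N_R:=\partial_rv_R-\partial_rU,
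\]
where $\partial_rv_R$ is the inner derivative. By \eqref{eq:planar} and \eqref{eq:asymptotics}, $\|N_R\|_{L^2(\partial B_R)}\to0$.

By Brouwer's theorem, $v_R$ has a zero $a_R\in B_R$. Along a sequence $R_k\to\infty$, with $a_k:=a_{R_k}$, the maps $v_{R_k}(\cdot+a_k)$ converge locally uniformly to some $v$, and $q_{R_k}(\cdot+a_k)$ converges weak-$*$. The part of a circle lying in a disc of radius $\rho$ has length at most $2\pi\rho$, so the term with $N_R$ disappears in the limit. Thus $v$ is a solution in $\R^2$, and $v(0)=0$.

Since $\int_{|x|>R}W(U)\,dx\to0$, Fatou's lemma and \eqref{eq:planar} give $2\int_{\R^2}W(v)\,dx\leq2\pi=\Lambda$. By \eqref{eq:pohozaev}, this implies \eqref{eq:hypothesis}. Proposition~\ref{rigidity} yields $v=OU$, and in particular $|v|<1$ everywhere.

If $R_k-|a_k|$ were bounded along a subsequence, then $|v|$ would equal $\lim f(R_k)=1$ at some point. Hence $R_k-|a_k|\to\infty$. The interior estimates then upgrade the convergence to $C^1_\loc$.

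\smallskip
\emph{Step 3. For $n\geq3$, there is a zero near the center.} Let $\Theta:=\Lambda/(n-2)=\int_{B_1}|\nabla H|^2\,dx$ and $\tilde v_R(x):=v_R(Rx)$. By minimality and \eqref{eq:eU},
\begin{align}\label{eq:upper}
\int_{B_1}\big(|\nabla\tilde v_R|^2+R^2W(\tilde v_R)\big)\,dx=R^{2-n}E(v_R;B_R)\leq\Theta+o(1).
\end{align}
Every weak $H^1(B_1)$ limit point of $\tilde v_R$ as $R\to\infty$ takes values in $\bs^{n-1}$, has the same trace as $H$, and has Dirichlet energy at most $\Theta$. By Proposition~\ref{lin}, it equals $H$. With \eqref{eq:upper}, this gives
\begin{align}\label{eq:strong}
\tilde v_R\to H\ \text{ in }H^1(B_1),\qquad R^2W(\tilde v_R)\to0\ \text{ in }L^1(B_1).
\end{align}

Fix $\delta\in(0,1/4)$. We show that $v_R$ has a zero in $B_{\delta R}$ for all large $R$. Let $\epsilon\in(0,\delta/2)$ and $|y|=\delta R$, and let $M_y$ refer to $v_R$. By \eqref{eq:strong},
\[
M_y(\epsilon R)\leq\epsilon^{2-n}\int_{B_\epsilon(y/R)}|\nabla H|^2\,dx+o(1)\leq C\frac{\epsilon^2}{\delta^2}+o(1),
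\]
uniformly in $y$. Given $\beta>0$, we can thus fix $\epsilon$ so that, for large $R$, Lemma~\ref{pohozaev} gives
\[
M_y(t)\leq\beta\qquad\text{for all }|y|=\delta R\text{ and }0<t\leq\epsilon R .
\]

Let $m(y,t)$ be the mean of $v_R$ over $B_t(y)$, let $m(y,0):=v_R(y)$, and put $t_0:=1/(8L)$. For $t_0\leq t\leq\epsilon R$, the Cauchy--Schwarz and Poincar\'e inequalities yield
\[
1-|m(y,t)|\leq\frac1{|B_t|}\int_{B_t(y)}\big(1-|v_R|+|v_R-m(y,t)|\big)\,dx\leq C\sqrt\beta\,\Big(\frac1{t_0}+1\Big).
\]
We choose $\beta$, depending only on $n$, so that the right-hand side is at most $1/2$. For $t\leq t_0$ we have $|m(y,t)-m(y,t_0)|\leq2Lt_0=1/4$. Therefore the continuous map $m$ does not vanish on $\partial B_{\delta R}\times[0,\epsilon R]$.

Finally, $H\cdot y/|y|\geq1/2$ on $B_\epsilon(y/R)$. By \eqref{eq:strong}, $m(y,\epsilon R)\cdot y>0$ for all $|y|=\delta R$ when $R$ is large. So $v_R|_{\partial B_{\delta R}}$ is homotopic in $\R^n\setminus\{0\}$ to the identity, and $v_R$ has a zero in $B_{\delta R}$.

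\smallskip
\emph{Step 4. Proof of \eqref{eq:claim} for $n\geq3$.} By Step~3, there are $R_k\to\infty$ and zeros $a_k$ of $v_{R_k}$ with $|a_k|/R_k\to0$. After passing to a subsequence, $v_{R_k}(\cdot+a_k)$ converges in $C^1_\loc$ to a solution $v$ in $\R^n$ with $v(0)=0$. For fixed $r$ and large $k$, monotonicity and \eqref{eq:upper} give
\[
r^{2-n}E(v_{R_k};B_r(a_k))\leq(R_k-|a_k|)^{2-n}E(v_{R_k};B_{R_k})\leq\Theta+o(1).
\]
Thus the function $M_0$ of $v$ is nondecreasing and bounded by $\Theta$. Consequently, $\liminf_{r\to\infty}rM_0'(r)=0$. By Lemma~\ref{pohozaev}, $\liminf_{r\to\infty}\Pi_0(r)\leq(n-2)\Theta=\Lambda$. Proposition~\ref{rigidity} gives $v=OU$, which proves \eqref{eq:claim}.
\end{proof}

\section{Connection between the forms $E$ and $\ci_\lambda$}\label{s:connection}

We return to $d\geq n$ and write $U:=G_1H=f(|x'|)H$. For $\phi\in H^1(\R^d;\R^n)$, define
\[
b(\phi):=|U+\phi|-|U|-H\cdot\phi,\qquad
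\cd[\phi]:=\int_{\R^d}\big(|\nabla\phi|^2+|\phi|^2-2b(\phi)\big)\,dx .
\]
Since $|U+\phi|\geq H\cdot(U+\phi)$, we have $b(\phi)\geq0$.

\begin{lemma}\label{deficit}
For every $\phi\in H^1(\R^d;\R^n)$, the function $b(\phi)$ is integrable, and
\[
\cd[\phi]\geq\int_{\R^d}|\nabla_{x''}\phi|^2\,dx\geq0 .
\]
For $d=n$, the middle term is zero.
\end{lemma}

\begin{proof}
Let first $d=n$ and $\phi\in C_c^\infty(B;\R^n)$. The equation $-\Delta U+U=H$ gives $\cd[\phi]=E(U+\phi;B)-E(U;B)$, which is nonnegative by Theorem~\ref{vortex}. For general $d$, we apply this for each fixed $x''$ and integrate. Hence
\[
2\int_{\R^d}b(\phi)\,dx\leq\int_{\R^d}\big(|\nabla_{x'}\phi|^2+|\phi|^2\big)\,dx,\qquad\phi\in C_c^\infty(\R^d;\R^n).
\]
Density and Fatou's lemma extend the inequality to $H^1$.
\end{proof}

The next proposition writes $\ci_1$ as a sum of two nonnegative terms.

\begin{proposition}\label{link}
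Let $\psi\in L^2(\R^d;\R^n)$, and suppose that $u:=H+\psi$ satisfies $|u|=1$ a.e. Put $\phi:=G_1\psi$ and $v:=G_1u=U+\phi$. Then
\begin{align}\label{eq:link}
\ci_1[\psi]=\cd[\phi]+2\int_{\R^d}\big(|v|-u\cdot v\big)\,dx\geq0 .
\end{align}
If $\ci_1[\psi]=0$, then $\psi=0$.
\end{proposition}

\begin{proof}
We have $\phi\in H^2$ and $\int(|\nabla\phi|^2+|\phi|^2)\,dx=\langle\psi,\phi\rangle$. Therefore
\[
\cd[\phi]=\langle\psi,\phi\rangle-2\int_{\R^d}b(\phi)\,dx .
\]
Since $1-u\cdot H=|\psi|^2/2$, we have pointwise
\[
|v|-u\cdot v=b(\phi)+\tfrac12f(|x'|)\,|\psi|^2-\psi\cdot\phi .
\]
These two formulae give the identity in \eqref{eq:link}. Both terms there are nonnegative, by Lemma~\ref{deficit} and because $|u|=1$.

Assume now that $\ci_1[\psi]=0$. If $d>n$, then $\nabla_{x''}\phi=0$ by Lemma~\ref{deficit}. As $\phi\in L^2$, we get $\phi=0$ and $\psi=(1-\Delta)\phi=0$.

Let $d=n$. Then $u\cdot v=|v|$ a.e., $|v|\leq1$, and $-\Delta v+v=u$. So $v$ is a solution in $\R^n$. The map $\phi=v-U$ is Lipschitz and square integrable, so it tends to zero at infinity. Hence $v(x)\cdot x>0$ for large $|x|$, and $v$ has a zero $a$.

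Since $\phi\in H^1$, there are $r_k\to\infty$ with
\[
r_k\int_{\partial B_{r_k}(a)}\big(|\nabla\phi|^2+|\phi|^2\big)\,dS\to0 .
\]
We have $e(v)^{1/2}\leq e(U)^{1/2}+(|\nabla\phi|^2+|\phi|^2)^{1/2}$, and $r^{3-n}\leq r$ for $r\geq1$. With \eqref{eq:eU}, it follows that
\[
\limsup_{k\to\infty}\Pi_a(r_k)\leq\limsup_{k\to\infty}r_k^{3-n}\int_{\partial B_{r_k}(a)}e(v)\,dS\leq\Lambda .
\]
By Proposition~\ref{rigidity}, $v=OU(\cdot-a)$. As $\phi$ vanishes at infinity, $O$ is the identity. Then \eqref{eq:asymptotics} gives
\[
\phi(x)=U(x-a)-U(x)=-\frac{a-(a\cdot H(x))H(x)}{|x|}+O(|x|^{-2}),\qquad|x|\to\infty .
\]
For $n\geq2$, this is square integrable only if $a=0$. Thus $\phi=0$ and $\psi=0$.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{representation}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{representation}]
Since $H$ is $0$-homogeneous, $\psi(\cdot/\sqrt\lambda)$ satisfies the same constraint as $\psi$. By scaling, $\ci_\lambda[\psi]=\lambda^{-d/2}\,\ci_1[\psi(\cdot/\sqrt\lambda)]$. Proposition~\ref{link} shows that this number is positive unless $\psi=0$.

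By the definition \eqref{eq:I},
\[
\langle\psi,(1-G_\lambda)\psi\rangle=\int_{\R^d}\big(1-f(\sqrt\lambda|x'|)\big)|\psi|^2\,dx+\ci_\lambda[\psi].
\]
All terms are nonnegative. We integrate with respect to $\mu$ and use \eqref{eq:resolventform} and Tonelli's theorem. This proves \eqref{eq:gsr}.

Now let $\psi=0$ outside $\Omega$, and let $u:=H+\psi$. Denote by $\ce_{\Omega,\lambda}$ the energy \eqref{eq:formlocal} with kernel $g_\lambda$. It is finite on bounded maps, and $\psi\in L^1\cap L^\infty$. Using $|u|=|H|=1$, we get
\begin{align*}
\ce_{\Omega,\lambda}[u]-\ce_{\Omega,\lambda}[H]
&=\iint\big(H(x)\cdot H(y)-u(x)\cdot u(y)\big)\,g_\lambda(x-y)\,dx\,dy\\
&=-2\int_{\R^d}\psi\cdot G_\lambda H\,dx-\langle\psi,G_\lambda\psi\rangle=\ci_\lambda[\psi].
\end{align*}
The last step uses Proposition~\ref{profile} and $-2\psi\cdot H=|\psi|^2$. We move $\ce_{\Omega,\lambda}[H]$ to the right-hand side and integrate with respect to $\mu$. This proves \eqref{eq:energyrep}.
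\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{hardycor}]
Take $\mu$ from Proposition~\ref{fractional}. By Proposition~\ref{profile},
\[
\ce_{\Omega,\lambda}[H]\leq\int_\Omega\int_{\R^d}|H(x)-H(y)|^2g_\lambda(x-y)\,dy\,dx=2\int_\Omega\big(1-f(\sqrt\lambda|x'|)\big)\,dx .
\]
Hence $\ce_\Omega[H]\leq2\Phi\int_\Omega|x'|^{-\alpha}dx$, which is finite because $\alpha<2\leq n$. Theorem~\ref{main} now follows from \eqref{eq:energyrep} with $\psi=u-H$. Corollary~\ref{hardycor} follows from \eqref{eq:gsr}, whose left-hand side is finite for $\psi\in H^{\alpha/2}$.
\end{proof}

\appendix

\section{Uniqueness in Lin's theorem}

\begin{proposition}\label{lin}
Let $d=n\geq3$. If $u\in H^1(B_1;\bs^{n-1})$ and $u=H$ on $\partial B_1$, then
\[
\int_{B_1}|\nabla u|^2\,dx\geq\int_{B_1}|\nabla H|^2\,dx,
\]
with equality only if $u=H$.
\end{proposition}

\begin{proof}
The inequality is Lin's theorem \cite{Lin}. Uniqueness is also known, and we recall a short argument. Suppose that equality holds, and extend $u$ by $H$ to $B_2$. By the inequality on $B_2$, the extension is a minimizing harmonic map. By Schoen and Uhlenbeck \cite{SU}, it is smooth outside a relatively closed set $Z\subset B_2$ of Hausdorff dimension at most $n-3$. Off $Z$ it solves $-\Delta u=|\nabla u|^2u$, so it is real analytic there \cite{Morrey}. The open set $B_2\setminus(Z\cup\{0\})$ is connected, and $u=H$ for $1<|x|<2$. Hence $u=H$ a.e.
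\end{proof}

\section{Auxiliary computations}\label{a:computations}

\begin{proof}[Proof of Proposition~\ref{fractional}]
Put $c_\alpha:=\pi^{-1}\sin(\pi\alpha/2)$. By the reflection formula, $c_\alpha\Gamma(1+\alpha/2)=1/|\Gamma(-\alpha/2)|$. Integrating first in $\lambda$, we get
\[
\nu_\mu(z)=c_\alpha\,\Gamma\Big(1+\frac\alpha2\Big)\int_0^\infty P_t(z)\,\frac{dt}{t^{1+\alpha/2}}
=\frac{2^\alpha\Gamma((d+\alpha)/2)}{\pi^{d/2}|\Gamma(-\alpha/2)|}\,|z|^{-d-\alpha}=\nu(z).
\]
Next, $\int_0^\infty\me{-\sqrt\lambda\,b}\lambda^{\alpha/2-1}d\lambda=2\Gamma(\alpha)b^{-\alpha}$ for $b>0$. So \eqref{eq:oneminusf} gives
\begin{align*}
|x'|^\alpha\cv_\mu(x)
&=2c_\alpha\Gamma(\alpha)(n-1)\int_0^1\theta^{1-\alpha}(1-\theta^2)^{\frac{n-3}2}\,d\theta\\
&=c_\alpha\Gamma(\alpha)(n-1)\,\frac{\Gamma\left(1-\frac\alpha2\right)\Gamma\left(\frac{n-1}2\right)}{\Gamma\left(\frac{n+1-\alpha}2\right)}
=\frac{2\,\Gamma(\alpha)\,\Gamma\left(\frac{n+1}2\right)}{\Gamma\left(\frac\alpha2\right)\Gamma\left(\frac{n+1-\alpha}2\right)} .
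\end{align*}
By the duplication formula for $\Gamma(\alpha)$, this is the constant $\Phi$ in \eqref{eq:Phi}.
\end{proof}

\end{document}
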